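\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\usepackage[nameinlink,capitalize]{cleveref}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{proposition}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[style=definition,sibling=theorem]{definition}
\declaretheorem[style=definition,sibling=theorem,
  refname={Convention,Conventions},Refname={Convention,Conventions}]{convention}
\declaretheorem[style=definition,numbered=no,title={Running Example}]{example}
\setlist[enumerate]{label=\upshape(\arabic*)}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
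\newcommand{\FP}{\mathrm{FP}}
\newcommand{\term}[1]{\textit{\textbf{\boldmath #1}}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{Coherence for free-by-polycyclic and virtually special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mapping tori of end-periodic graph maps supply finite models for finitely generated free-by-cyclic groups, the basic coherent groups of dimension two. We determine what takes their place in higher dimensions. Every free-by-polycyclic group is shown to be coherent, as is its group algebra over any field. Conversely, we prove that a finitely generated, coherent, virtually special group of rational cohomological dimension $n\ge1$ is virtually free-by-$\ZZ^{n-1}$. As a consequence we characterize the coherent cubulated hyperbolic groups, and find that their virtual cohomological dimension is at most three.
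\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A group is \emph{coherent} if each of its finitely generated subgroups is finitely presented. One of the main sources of such groups is the theorem of Feighn--Handel \cite{FH} that free-by-cyclic groups are coherent, whatever the rank of the free kernel. End-periodic graph maps give a picture of this theorem. Smith \cite{Smith} shows that the mapping torus of such a map compactifies to a finite 2-complex, and notes that Linton's solution of the Chong--Wise conjecture \cite{LintonEmb} puts every finitely generated $F_\infty\rtimes\ZZ$ in this form. The kernel consists of a finitely generated core, together with free generators that the monodromy shifts in from one end and out toward the other.

In dimension two, this picture accounts for coherence in a very large class of groups. Kielak--Linton \cite{KL} proved that a hyperbolic, virtually compact special group of rational dimension at most two is virtually free-by-cyclic exactly when its second $L^2$-Betti number vanishes, and Fisher \cite{Fisher} extended this to virtually RFRS groups. Fisher--Linton--S\'anchez-Peralta \cite{FLS} then showed that a finitely generated virtually RFRS group of rational dimension at most two is coherent if and only if it is virtually free-by-cyclic.

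Much less has been known in higher dimensions. There are several families of examples, such as 3-manifold groups, limit groups, and right-angled Artin groups on chordal graphs, each with its own proof of coherence; see Wise's survey \cite{Wise}. No coherent hyperbolic group of dimension four or more has been found. Wise has suggested that coherence may be a low-dimensional phenomenon among hyperbolic groups (see \cite[Section 1]{KL}), and M.~Kapovich \cite{Kapovich} proved incoherence for arithmetic hyperbolic manifolds of simplest type in dimensions at least four. In this article we characterize the coherent virtually special groups of every dimension, and confirm Wise's suggestion for cubulated groups.

\subsection{Main findings}
Our first result extends the theorem of Feighn--Handel from cyclic to polycyclic quotients. Throughout the paper, free groups may have infinite rank.

\begin{restatable*}{theorem}{polycyclicTheorem}\label{thm:polycyclic}
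Let $G$ be a group with a free normal subgroup $N$ such that $G/N$ is virtually polycyclic. Then $kG$ is coherent for every field $k$, and every finitely generated subgroup of $G$ virtually has a finite classifying space. In particular, $G$ is coherent.
\end{restatable*}

For $G/N=\ZZ$, coherence of the rational group algebra is due to Jaikin-Zapirain--Linton \cite{JZL}. We follow their strategy of proving homological finiteness with the help of a skew field, and then upgrading it by a splitting theorem. Their argument relies on relation modules being projective, which fails above dimension two. We prove instead that a finitely generated $kG$-module is finitely presented whenever it satisfies a weak flatness condition over $kN$ (\cref{prop:regular-fp}). The proof combines Hilbert's argument by leading coefficients with a closure operation modeled on the $L^2$-closures of \cite{JZ}.

Our main theorem is a converse. We call a group \emph{virtually special} if it has a finite-index subgroup that embeds in a finitely generated right-angled Artin group. This class contains the Coxeter groups \cite{HW} and, by Agol's theorem \cite{Agol13}, the cubulated hyperbolic groups. Its members are virtually RFRS \cite{Agol08} and have finite rational cohomological dimension $\cd_\QQ$.

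\begin{restatable*}{theorem}{mainTheorem}\label{thm:main}
Let $G$ be an infinite, finitely generated, virtually RFRS group with $\cd_\QQ G=n<\infty$. The following are equivalent.
\begin{enumerate}
\item $G$ is virtually free-by-$\ZZ^{n-1}$.
\item $G$ is virtually free-by-polycyclic.
\item The group algebra $\QQ G$ is coherent.
\item Every finitely generated subgroup of $G$ is of type $\FP_\infty(\QQ)$.
\end{enumerate}
These conditions imply that $G$ is coherent. If $G$ is virtually special, they hold if and only if $G$ is coherent.
\end{restatable*}

The proof looks for the end-periodic picture inside an arbitrary RFRS group. Starting from Kielak's work on virtual fibering \cite{Kielak}, we find a virtual map to $\ZZ$ whose kernel is the free product of a finitely generated group and a free group. We attribute the idea of decomposing the kernel in this way to \cite{FLS}, and claim no novelty for it in the case of a single group. What we need, and prove in full in \cref{thm:end-periodic}, is a single map that does this for all conjugates of finitely many prescribed subgroups. That version can be applied again to the finitely generated factors it produces, and each repetition lowers their dimension.

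When $\ZZ^2$ subgroups are excluded, the repetition stops almost at once.

\begin{restatable*}{theorem}{hyperbolicTheorem}\label{thm:hyperbolic}
Let $G$ be an infinite, finitely generated, virtually special group with no subgroup isomorphic to $\ZZ^2$; for instance, an infinite cubulated hyperbolic group. Then $G$ is coherent if and only if it has a finite-index subgroup of the form
\[
(S_1*\dots*S_m*F)\rtimes\ZZ,
\]
where $m\ge0$, each $S_i$ is a closed hyperbolic surface group, and $F$ is free. In particular, if $G$ is coherent then its virtual cohomological dimension is at most three.
\end{restatable*}

\subsection{Consequences and further questions}
By \cref{thm:main}, a Coxeter group is coherent exactly when it is virtually free-by-abelian. For virtually special groups, coherence of the group is equivalent to coherence of its rational group algebra, and either one forces all finitely generated subgroups to have finite classifying spaces virtually. We also show that a closed aspherical $n$-manifold, $n\ge2$, with coherent virtually special fundamental group has a finite cover whose fundamental group is surface-by-$\ZZ^{n-2}$ (\cref{cor:PD}).

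The hypothesis on the quotient in \cref{thm:polycyclic} is close to optimal. Suppose a finitely generated group $Q$ has a subgroup $A$ that is not finitely generated. The HNN extension $\gen{Q,x\mid [x,a]=1,\ a\in A}$ is finitely generated, and by Britton's lemma it is not finitely presented. The kernel of its retraction to $Q$ acts freely on the Bass--Serre tree, so it is a free-by-$Q$ group. Thus, for finitely generated virtually solvable $Q$, all free-by-$Q$ groups are coherent if and only if $Q$ is virtually polycyclic.

Several questions remain. We use specialness only to pass from coherence to condition (4) of \cref{thm:main}, and do not know whether the RFRS property suffices for this. Our methods say nothing about hyperbolic groups that are not virtually RFRS. Finally, the embedding theorems of \cite{Smith,LintonEmb} now have a natural analog in higher rank: does every finitely generated free-by-abelian group embed in a (finitely generated free)-by-abelian group?

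\section{Free-by-polycyclic groups}

\subsection{Rings, modules, and finiteness}
All modules are left modules. A ring is \term{coherent} if its finitely generated left ideals are finitely presented. Over such a ring, every finitely presented module has a resolution by finitely generated free modules. A group $G$ is of \term{type $\FP_\infty(k)$} if the trivial $kG$-module $k$ has such a resolution. We write $I_G$ for the augmentation ideal of $kG$. We will often use the fact that if a module $A$ is finitely generated and $A/L$ is finitely presented, then $L$ is finitely generated.

\begin{lemma}\label{lem:ring-to-group}
If $k$ is a field and $kG$ is coherent, then every finitely generated subgroup $X\le G$ is of type $\FP_\infty(k)$.
\end{lemma}

\begin{proof}
Since $kG$ is free over $kX$, induction from $kX$ to $kG$ is exact, and a $kX$-module is finitely generated if and only if its induced module is. The module induced from $I_X$ is the finitely generated left ideal $kG\,I_X$. By coherence and Schanuel's lemma, the kernel at the end of any partial resolution of $I_X$ by finitely generated free modules is therefore finitely generated.
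\end{proof}

\subsection{Regular modules}

\begin{convention}\label{conv:G}
For the rest of this section, $k$ is a field, $N$ is a free normal subgroup of $G$, and $G/N$ is virtually polycyclic. We put $R=kN$. The letter $H$ denotes a subgroup with $N\le H\le G$.
\end{convention}

\begin{example}
Let $G=\ZZ^3*\ZZ$, where $\ZZ^3=\gen{a,b,c}$ and $\ZZ=\gen{x}$. The kernel $N$ of the retraction to $\ZZ^3$ is freely generated by the conjugates of $x$ under $\ZZ^3$. So $G$ satisfies \cref{conv:G}, although it has dimension three and cannot be virtually free-by-cyclic.
\end{example}

The ring $R$ is a free ideal ring, so submodules of free $R$-modules are free \cite{Lewin,Cohn}. It embeds in its universal field of fractions $D$, the skew field obtained by universally inverting all full square matrices over $R$ \cite[Chapter 7]{Cohn}. In particular, $R\to D$ is an epimorphism of rings, and every automorphism of $R$ extends uniquely to $D$. Thus $G$ acts on $D$, extending its action on $R$ by conjugation.

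For an $R$-module $M$, write $M_D=D\otimes_RM$. If $M$ is a $kH$-module, then $H$ acts on $M_D$ by $h(d\otimes m)=hdh^{-1}\otimes hm$. This makes $M_D$ a module over the crossed product $D*(H/N)$, with submodules the $H$-invariant subspaces. The crossed product is Noetherian because $H/N$ is virtually polycyclic \cite[Proposition 1.6]{Passman}. Hence \emph{if $M$ is finitely generated over $kH$, then $M_D$ is a Noetherian module}.

\begin{definition}[Regular modules and independent submodules]
An $R$-module $M$ is \term{regular} if $\Tor_1^R(D,M)=0$. A $kH$-module is regular if it is so as an $R$-module. For a submodule $A\le M$, we write $DA$ for the image of $A_D\to M_D$, and call $A$ \term{independent} in $M$ if this map is injective.
\end{definition}

\begin{proposition}\label{prop:regular}
The following hold.
\begin{enumerate}
\item Submodules and direct limits of regular modules are regular.
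\item If $M$ is regular, then $A\le M$ is independent if and only if $M/A$ is regular.
\item Free $R$-modules and $D$-vector spaces are regular.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\Tor_2^R$ vanishes and $\Tor$ commutes with direct limits, (1) and (2) follow from the long exact sequence. For (3), it is enough to recall why $\Tor_1^R(D,D)=0$. Given an exact sequence $0\to D\to X\to D\to0$ of $R$-modules, the five lemma shows that full matrices act invertibly on the powers of $X$. The sequence is thus one of $D$-vector spaces, and it splits. So $\Ext^1_R(D,D)=0$, and this group is the $D$-dual of $\Tor_1^R(D,D)$.
\end{proof}

\subsection{Finite presentations of regular modules}
We say that $H$ has \term{property $(*)$} if every finitely generated regular $kH$-module is finitely presented.

\begin{proposition}\label{prop:regular-fp}
The group $G$ has property $(*)$.
\end{proposition}

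\begin{proof}
First consider $N$. If $R^r/Z$ is regular, then $Z$ is a free $R$-module and $Z_D$ embeds in $D^r$. Thus $Z$ has rank at most $r$, and $N$ has $(*)$.

Property $(*)$ passes from $H$ to any group containing it with finite index, because a module for the larger group is finitely presented as soon as its restriction to $kH$ is. In \cref{lem:cyclic} below, we show that it also passes to extensions by $\ZZ$. Since $G/N$ has a poly-$\ZZ$ subgroup of finite index, the result follows by induction.
\end{proof}

\subsubsection{Enlarging to an independent submodule}
The next lemma plays the part of enlarging a core.

\begin{lemma}\label{lem:closure}
Suppose $H$ has $(*)$, and let $A$ be a finitely generated submodule of a $kH$-module $M$. Then $A$ lies in a finitely generated independent submodule $A'\le M$ with $DA'=DA$.
\end{lemma}

\begin{proof}
The kernel of $A_D\to M_D$ is finitely generated, as $A_D$ is Noetherian. Since $M$ is the directed union of its finitely generated submodules, this kernel already dies in $B_D$ for some finitely generated $B$ with $A\le B\le M$. Let $W$ be the image of $A_D$ in $B_D$. By the choice of $B$, it maps isomorphically onto $DA$.

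Define $A'$ to be the kernel of the $kH$-linear map $B\to B_D/W$. It contains $A$. The quotient $B/A'$ embeds in a $D$-vector space, so it is regular. By $(*)$ it is finitely presented, and so $A'$ is finitely generated. Regularity of $B/A'$ also shows that $A'_D\to B_D$ is injective. The image of this map contains $W$ and, by the definition of $A'$, lies in $W$. Hence $A'_D$ maps isomorphically onto $DA$.
\end{proof}

\subsubsection{Passing to a cyclic extension}

\begin{lemma}\label{lem:cyclic}
Suppose $N\le H\trianglelefteq H'\le G$, with $H'/H$ infinite cyclic. If $H$ has $(*)$, then so does $H'$.
\end{lemma}

\begin{proof}
Let $t\in H'$ generate $H'/H$, and let $M$ be a finitely generated regular $kH'$-module. For a subgroup $X$ of the additive group of $M$ or $M_D$, write
\[
X[i,j]=t^iX+t^{i+1}X+\dots+t^jX.
\]
Multiplication by $t$ takes $kH$-submodules of $M$ to $kH$-submodules, and preserves their finite generation and independence. Also $D(X[i,j])=(DX)[i,j]$ when $X$ is such a submodule. The proof has three steps.

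\smallskip
\emph{Step 1: there is a finitely generated $kH$-submodule $A$, generating $M$ over $kH'$, such that $A[0,j]$ is independent for every $j\ge0$.}

Start with any finitely generated $kH$-submodule $A_0$ that generates $M$ over $kH'$, and put $W=DA_0$. The subspaces $W\cap W[-j,-1]$ form an ascending chain of submodules of the Noetherian $D*(H/N)$-module $W$. Choose $m\ge1$ so that the chain is constant for $j\ge m$. We claim that
\begin{equation}\label{eq:overlap}
W[0,m+j-1]\cap W[j,m+j]=W[j,m+j-1]\qquad\text{for all }j\ge1.
\end{equation}
Indeed, write an element of the left side as $w'+w$, with $w'\in W[j,m+j-1]$ and $w\in t^{m+j}W$. Then
\[
t^{-m-j}w\in W\cap W[-m-j,-1]=W\cap W[-m,-1],
\]
so $w\in W[j,m+j-1]$. The reverse inclusion is clear.

By \cref{lem:closure}, there is a finitely generated independent $kH$-submodule $A\supseteq A_0[0,m]$ with $DA=W[0,m]$. We show by induction on $j$ that $A[0,j]$ is independent, the case $j=0$ being given. For $j\ge1$, the module $U=A_0[j,m+j-1]$ lies in both $t^{j-1}A$ and $t^jA$. By \eqref{eq:overlap},
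\[
D(A[0,j-1])\cap D(t^jA)=DU.
\]
Every element $z\in A[0,j]_D$ is the difference of the images of some $x\in A[0,j-1]_D$ and $y\in(t^jA)_D$. Suppose $z$ maps to zero in $M_D$. Then $x$ and $y$ have the same image in $M_D$, which is also the image of some $u\in U_D$. Since $A[0,j-1]$ and $t^jA$ are independent, $u$ maps to $x$ in $A[0,j-1]_D$ and to $y$ in $(t^jA)_D$. Thus $z=0$.

\smallskip
\emph{Step 2: the ascending chain $L_j=A\cap A[-j,-1]$ is eventually constant.}

By Step 1, the submodule $A[-j,-1]=t^{-j}A[0,j-1]$ is independent. So $M/A[-j,-1]$ is regular, as is its submodule $A/L_j$. Put $L=\bigcup_jL_j$. The module $A/L$ is the direct limit of the $A/L_j$, so it too is regular. By $(*)$ it is finitely presented over $kH$. Therefore $L$ is finitely generated, and $L=L_q$ for some $q$.

\smallskip
\emph{Step 3: $M$ is finitely presented.}

Being regular and finitely generated, $A$ and $A[0,q]$ are finitely presented over $kH$. Consider the surjection
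\[
\Phi\colon kH'\otimes_{kH}A=\bigoplus_{i\in\ZZ}t^i\otimes A\longrightarrow M,
\]
whose domain is finitely presented over $kH'$. Let $Z$ be the intersection of $\ker\Phi$ with $\bigoplus_{i=0}^qt^i\otimes A$. This is the kernel of a map from a finitely generated $kH$-module onto $A[0,q]$, so it is finitely generated.

We claim that $Z$ generates $\ker\Phi$. After multiplying by a power of $t$, an element of $\ker\Phi$ has the form $z=\sum_{i=0}^jt^i\otimes a_i$. If $j\le q$, then $z\in Z$. Otherwise $a_j\in L_j=L_q$, so there is an element $z'\in Z$ whose term of degree $q$ is $t^q\otimes a_j$. Then $z-t^{j-q}z'$ is supported in degrees $0,\dots,j-1$, and the claim follows by induction on $j$.
\end{proof}

\subsection{Finite classifying spaces}
To pass from modules to groups, we use a theorem of Bieri--Strebel \cite[Theorem A]{BS}: if a group $X$ of type $\FP_2(\QQ)$ maps onto $\ZZ$, then $X$ is an HNN extension whose base and associated subgroups are finitely generated subgroups of the kernel.

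\polycyclicTheorem

\begin{proof}
The module $kG$ is free over $R$, so its left ideals are regular by \cref{prop:regular}. Thus $kG$ is coherent by \cref{prop:regular-fp}, and every finitely generated subgroup of $G$ is of type $\FP_\infty(\QQ)$ by \cref{lem:ring-to-group}.

Every finitely generated subgroup has a finite-index subgroup $X$ whose image in $G/N$ is poly-$\ZZ$. We show that such an $X$ has a finite classifying space, by induction on the Hirsch length of the image. If the image is trivial, then $X$ is free of finite rank. Otherwise the image maps onto $\ZZ$, and Bieri--Strebel write $X$ as an HNN extension of finitely generated subgroups whose images are poly-$\ZZ$ of smaller Hirsch length. These have finite classifying spaces, and the corresponding graph of spaces is a finite classifying space for $X$.
\end{proof}

\section{End-periodic characters}

\subsection{Cores and characters}
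A group $G$ is \term{RFRS} if it has a chain $G=G_0\ge G_1\ge\cdots$ of finite-index normal subgroups with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\QQ)$. The property passes to subgroups. RFRS groups are torsion-free, and the nontrivial finitely generated ones map onto $\ZZ$.

\begin{definition}[Finite cores]
A torsion-free group $L$ has a \term{finite core} if it is the free product of a finitely generated group and a free group.
\end{definition}

By the theorems of Grushko and Stallings, such a group can be written
\[
L=L_1*\dots*L_m*F,
\]
where $m\ge0$, each $L_i$ is finitely generated and one-ended, and $F$ is free. We call the $L_i$ \term{core factors} of $L$. Each is its own normalizer in $L$. By the Kurosh subgroup theorem, their conjugates are exactly the maximal freely indecomposable non-cyclic subgroups of $L$. In particular, every automorphism of $L$ permutes the $m$ conjugacy classes of core factors.

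\begin{convention}
A \term{virtual character} of $G$ is an epimorphism $\chi\colon H\to\ZZ$ defined on a finite-index subgroup $H\le G$. We always write $K$ for its kernel, and $t$ for an element of $H$ with $\chi(t)=1$.
\end{convention}

\begin{definition}[End-periodic characters]
Let $G$ be torsion-free. A virtual character $\chi$ is \term{end-periodic on} a subgroup $P\le G$ if it is nonzero on $H\cap P$, and $K\cap P$ has a finite core.
\end{definition}

This is an algebraic counterpart of the notion in \cite{Smith}, in which the core need not be a graph.

\begin{example}
Define $\chi$ on $G=\gen{a,b,c}*\gen{x}$ by sending $a$ to $1$ and the other generators to $0$. Its kernel is the free product of $\gen{b,c}\cong\ZZ^2$ with the free group on the elements $a^ixa^{-i}$, $i\in\ZZ$. So $\chi$ is end-periodic on $G$, with a single core factor. The monodromy fixes this factor and shifts the free generators.
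\end{example}

\subsection{Linnell fields and Novikov rings}
Let $G$ be a nontrivial finitely generated RFRS group. Its rational group algebra embeds in the Linnell skew field $\cD(G)$. Given a virtual character, let
\[
\Lambda^+=\QQ K((t)),\qquad \Lambda^-=\QQ K((t^{-1}))
\]
be the two \term{Novikov rings} of $H$. They consist of twisted Laurent series whose degrees are bounded below and above, respectively. We use the following facts.
\begin{enumerate}[label=\upshape(N\arabic*)]
\item\label{N1} The natural map $\cD(H)\otimes_{\QQ H}\QQ G\to\cD(G)$ is an isomorphism \cite[Chapter 10]{Luck}.
\item\label{N2} The skew field $\cE^\pm=\cD(K)((t^{\pm1}))$ contains both $\Lambda^\pm$ and $\cD(H)$, compatibly with the inclusions of $\QQ H$ \cite[Lemma 10.69]{Luck}, \cite[Section 2]{KL}.
\item\label{N3} If $B$ is a square matrix over $\QQ G$ that is invertible over $\cD(G)$, then there is a virtual character such that $\Lambda^+\otimes_{\QQ H}\coker B=0$ and $\Lambda^-\otimes_{\QQ H}\coker B=0$.
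\end{enumerate}
The last is Kielak's theorem \cite[Theorem 5.2]{Kielak}, applied to the two-term complex defined by $B$. That theorem gives a finite-index subgroup $H$ and a nonempty, open, antipodally symmetric subset of $H^1(H;\RR)$ on which the Novikov homology vanishes. We take $\chi$ to be a positive multiple of a nonzero rational point of this subset.

\subsection{Existence of end-periodic characters}

\begin{theorem}\label{thm:end-periodic}
Let $P_1,\dots,P_l$ be nontrivial finitely generated subgroups of a finitely generated RFRS group $G$, with $l\ge1$. There is a virtual character of $G$ that is end-periodic on every conjugate of every $P_i$.
\end{theorem}

\begin{proof}
We rely on two lemmas proved below, one about modules and one that converts its conclusion into a free product decomposition.

Choose a nontrivial element $p_i$ in each $P_i$, and apply \cref{lem:modules} to the finitely generated $\QQ G$-modules
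\[
\QQ G\,I_{P_i}\qquad\text{and}\qquad\QQ[G/\gen{p_i}]=\QQ G/\QQ G(p_i-1),\qquad 1\le i\le l.
\]
Let $\chi$ be the resulting virtual character, and let $P=gP_ig^{-1}$. Right multiplication by $g^{-1}$ identifies $\QQ G\,I_{P_i}$ with $\QQ G\,I_P$. Over $\QQ K$, the latter is thus the direct sum of a free module and a finitely generated module. By \cref{lem:free-product}, the group $K\cap P$ has a finite core.

Since $p_i-1$ is invertible in $\cD(G)$, the module $\QQ[G/\gen{p_i}]$ is finitely generated over $\QQ K$. In other words, $K$ has finitely many orbits on $G/\gen{p_i}$. If $\chi$ vanished on $H\cap g\gen{p_i}g^{-1}$, the cosets $t^jg\gen{p_i}$, $j\in\ZZ$, would lie in distinct orbits. So $\chi$ is nonzero on $H\cap P$.
\end{proof}

\subsubsection{Splitting off a free module}

\begin{lemma}\label{lem:modules}
Let $G$ be a nontrivial finitely generated RFRS group, and $M_1,\dots,M_r$ finitely generated $\QQ G$-modules. There is a virtual character such that each $M_i$, as a $\QQ K$-module, is the direct sum of a free module and a finitely generated module. The free summand is zero if $\cD(G)\otimes_{\QQ G}M_i=0$.
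\end{lemma}

\begin{proof}
Some subset of a finite generating set of $M_i$ gives a basis of $\cD(G)\otimes_{\QQ G}M_i$. So there is a map $f_i\colon E_i\to M_i$ from a finitely generated free $\QQ G$-module that becomes an isomorphism over $\cD(G)$. Its cokernel $C_i$ vanishes over $\cD(G)$. If $C_i$ is generated by $s$ elements, then some $s$ relations among them form a matrix $B_i$ that is invertible over $\cD(G)$, and $C_i$ is a quotient of $\coker B_i$. Apply \ref{N3} to the block sum of the $B_i$. This gives one virtual character for which $\Lambda^\pm\otimes_{\QQ H}C_i=0$ for all $i$. We now fix $i$ and drop it from the notation. Tensor products are over $\QQ H$.

We first check that $C$ is finitely generated over $\QQ K$, by the usual truncation argument. Let $c$ be a finite column of generators of $C$ over $\QQ H$. As $\Lambda^+\otimes C=0$, there are finite matrices $J$ over $\QQ H$ and $Y$ over $\Lambda^+$ with $Jc=0$ and $YJ=1$. Truncating the entries of $Y$ in high enough degree gives a relation $c=Y^+c$, where $Y^+$ is a matrix over $\QQ H$ supported in positive degrees. Likewise $c=Y^-c$, with $Y^-$ supported in negative degrees. Let $m$ bound the absolute values of the degrees in $Y^+$ and $Y^-$. By induction on $|j|$, the entries of every $t^jc$ lie in the $\QQ K$-span of the entries of $t^{-m}c,\dots,t^mc$. So these generate $C$.

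Next, the map $\Lambda^\pm\otimes E\to\Lambda^\pm\otimes M$ is an isomorphism. It is onto because $\Lambda^\pm\otimes C=0$. It is injective because $\Lambda^\pm\otimes E$ embeds in $\cE^\pm\otimes E$, and $\cE^\pm\otimes E\to\cE^\pm\otimes M$ is an isomorphism by \ref{N1} and \ref{N2}. We obtain $\QQ H$-linear maps
\[
\rho^\pm\colon M\longrightarrow\Lambda^\pm\otimes M\cong\Lambda^\pm\otimes E
\]
such that $\rho^\pm f$ is the natural inclusion of $E$.

Fix a $\QQ H$-basis of $E$, so that $\Lambda^\pm\otimes E$ consists of Laurent series in $t^{\pm1}$ and $E$ consists of the Laurent polynomials. For $v\in M$, define
\[
\rho(v)=\bigl(\text{terms of $\rho^+(v)$ of degree $<0$}\bigr)+\bigl(\text{terms of $\rho^-(v)$ of degree $\ge0$}\bigr).
\]
Both sums are finite, so $\rho$ takes values in $E$. It is $\QQ K$-linear, and $\rho f=\mathrm{id}_E$. Therefore $M\cong E\oplus C$ over $\QQ K$, where $E$ is free and $C$ is finitely generated.
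\end{proof}

\subsubsection{Splitting off a free group}
We use the Almost Stability Theorem of Dicks--Dunwoody \cite[Theorem III.8.5]{DD}, in the following form. Let a group $L$ act freely on a set $\Omega$, and let $\xi\colon\Omega\to\QQ$ be a function such that $g\xi-\xi$ has finite support for all $g\in L$. Then the $L$-set $\xi+\QQ[\Omega]$ is the vertex set of a tree on which $L$ acts without inversions and with finite edge stabilizers.

\begin{lemma}\label{lem:free-product}
Let $K$ and $P$ be subgroups of a torsion-free group $G$. Suppose that $\QQ G\,I_P=E\oplus C$ as $\QQ K$-modules, with $E$ free and $C$ finitely generated. Then $L=K\cap P$ has a finite core.
\end{lemma}

\begin{proof}
Choose representatives for the cosets $Lp$ in $P$, with $1$ representing $L$. Each element of $KP$ is uniquely $ur$, with $u\in K$ and $r$ a representative. Define a $\QQ K$-linear map $\theta\colon\QQ G\to\QQ K$ by $\theta(ur)=u$, and $\theta(y)=0$ for $y\in G-KP$. It takes each element $y(p-1)$, with $y\in G$ and $p\in P$, into $\QQ K\,I_L$. Since $C$ is finitely generated, there is a finitely generated subgroup $L_0\le L$ with $\theta(C)\subseteq\QQ K\,I_{L_0}$.

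Let $\pi\colon\QQ G\to\QQ[L/L_0]$ be the map that applies $\theta$, deletes the terms outside $L$, and passes to cosets. It is $\QQ L$-linear, it vanishes on $C$, and it sends $1$ to the coset $[L_0]$. Every element of $\pi(E)$ has coefficient sum zero.

For $g\in L$, let $d(g)$ be the $E$-component of $g-1$. Then
\[
d(gh)=d(g)+g\,d(h)\qquad\text{and}\qquad\pi(d(g))=(g-1)[L_0].
\]
As $E$ is free over $\QQ L$, we may write $E=\QQ[\Omega]$ for a free $L$-set $\Omega$. Choose a point $\omega$ in each orbit, and let $\xi(g\omega)$ be the negative of the coefficient of $g\omega$ in $d(g)$. The first identity above gives $g\xi-\xi=d(g)$ for all $g\in L$. Hence $\xi+E$ is the vertex set of an $L$-tree $T$. Its edge stabilizers are trivial, because $L$ is torsion-free.

Let $S$ be the stabilizer of a vertex $\xi+e$. For $g\in S$ we have $d(g)+(g-1)e=0$. Applying $\pi$ shows that $S$ fixes the element $[L_0]+\pi(e)$, whose coefficient sum is $1$. So $S$ preserves a nonempty finite subset of $L/L_0$, and a finite-index subgroup of $S$ is conjugate into $L_0$.

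Since $L_0$ is finitely generated, it acts cocompactly on some subtree $T_0\subseteq T$. Let $v$ be a vertex with nontrivial stabilizer $S$. After translating $v$, we may assume that $S\cap L_0$ has finite index in $S$. This nontrivial group fixes only one point of $T$, and it fixes the point of $T_0$ nearest to $v$. Thus $v\in T_0$. Moreover $S\cap L_0$ is a free factor of $L_0$, so it is finitely generated, and hence so is $S$.

We have shown that there are finitely many orbits of vertices with nontrivial stabilizer, and that these stabilizers are finitely generated. By Bass--Serre theory, $L$ is the free product of finitely many of them and a free group.
\end{proof}

\section{Coherent special groups}

\subsection{The normalizers of core factors}
We now iterate \cref{thm:end-periodic}. Progress will be measured by the following notion.

\begin{definition}[Depth]
A subgroup $P\le G$ \term{has depth $j$} if it is normal in some subgroup $Y\le G$ with $Y/P\cong\ZZ^j$.
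\end{definition}

Every subgroup has depth $0$, and a subgroup may have several depths.

\begin{lemma}\label{lem:depth}
Suppose $P\le G$ has depth $j$, and a virtual character of $G$ is end-periodic on $P$. Then every core factor of $K\cap P$ has depth $j+1$.
\end{lemma}

\begin{proof}
Let $Y$ be as in the definition, and put $L=K\cap P$. The group $Y\cap H$ normalizes $L$, and $(Y\cap H)/L$ embeds in $(Y/P)\times\ZZ$ by way of $\chi$. Its image projects to a finite-index subgroup of $Y/P$, and meets the second factor nontrivially because $\chi$ is nonzero on $H\cap P$. Thus $(Y\cap H)/L\cong\ZZ^{j+1}$.

Let $L_1$ be a core factor, and $Y_1$ its normalizer in $Y\cap H$. Then $Y_1L$ is the stabilizer of the $L$-conjugacy class of $L_1$. It has finite index in $Y\cap H$, as there are only finitely many such classes. Since $Y_1\cap L=L_1$, we get $Y_1/L_1\cong Y_1L/L\cong\ZZ^{j+1}$.
\end{proof}

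Depth is bounded by dimension, through a standard computation.

\begin{lemma}\label{lem:dimension}
Let $k$ be $\ZZ$ or $\QQ$. Suppose $P$ is of type $\FP_\infty(k)$ and is normal in $Y$, with $Y/P\cong\ZZ^j$. Then $H^{i+j}(Y;kY)\cong H^i(P;kP)$ for all $i$. If $\cd_kY<\infty$, then $\cd_kY=\cd_kP+j$.
\end{lemma}

\begin{proof}
Extensions by $\ZZ$ preserve type $\FP_\infty(k)$, so it is enough to treat $j=1$. The cohomology of $P$ commutes with direct sums. Thus $H^i(P;kY)$ is a sum of copies of $H^i(P;kP)$ indexed by $\ZZ$, which $Y/P$ shifts. The invariants vanish and the coinvariants form a single copy, so the Wang sequence gives the isomorphism. For a group of type $\FP_\infty(k)$ and finite dimension, the dimension is the top degree of nonzero cohomology with group ring coefficients.
\end{proof}

\subsection{The characterization of coherence}

\mainTheorem

\begin{proof}
Clearly (1) implies (2). If (2) holds, then the normal core in $G$ of the free subgroup is free, with virtually polycyclic quotient. By \cref{thm:polycyclic}, both $\QQ G$ and $G$ are coherent, which gives (3). \Cref{lem:ring-to-group} shows that (3) implies (4). If $G$ is virtually special and coherent, then (4) follows from \cref{lem:special} below, since type $\FP_\infty(\QQ)$ passes to finite-index overgroups.

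It remains to deduce (1) from (4). Passing to a finite-index subgroup, which does not change $\cd_\QQ$, we may assume that $G$ is RFRS. If $G$ is free, then $n=1$ and there is nothing to prove. Otherwise we construct, for $j=0,1,\dots$, subgroups $N_j\le H_j\le G$ and a finite set $\cP_j$ of subgroups of $G$ such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item $H_j$ has finite index, and $N_j$ is the kernel of a homomorphism $H_j\to\ZZ^j$;
\item each member of $\cP_j$ is finitely generated, is not free, and has depth $j$;
\item $N_j$ is the free product of a free group and a family of subgroups, each contained in a $G$-conjugate of a member of $\cP_j$.
\end{enumerate}
Begin with $H_0=N_0=G$ and $\cP_0=\{G\}$. We stop as soon as $\cP_j$ is empty.

If $\cP_j$ is nonempty, \cref{thm:end-periodic} gives a virtual character $\chi\colon H\to\ZZ$ that is end-periodic on all $G$-conjugates of its members. These conjugates fall into finitely many $H$-conjugacy classes. For one representative $P$ of each class, decompose $K\cap P$ into core factors and a free group, and let $\cP_{j+1}$ consist of all the core factors obtained. Put
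\[
H_{j+1}=H_j\cap H,\qquad N_{j+1}=N_j\cap K.
\]
Property (i) is immediate, and (ii) follows from \cref{lem:depth}. For (iii), apply the Kurosh subgroup theorem to $N_{j+1}\le N_j$. It writes $N_{j+1}$ as the free product of a free group and subgroups of groups $K\cap P'$, where $P'$ is a $G$-conjugate of a member of $\cP_j$. Since $K$ is normal in $H$, each $K\cap P'$ is conjugate to $K\cap P$ for one of our representatives. A second application of the Kurosh theorem gives (iii).

A torsion-free group of rational dimension at most one is free \cite{Dunwoody}. So any $P\in\cP_j$ has $\cd_\QQ P\ge2$. By (4), $P$ is of type $\FP_\infty(\QQ)$, and \cref{lem:dimension} gives $j+2\le n$. Hence the construction stops at some $j\le n-1$. At that stage $N_j$ is free by (iii), and $H_j/N_j\cong\ZZ^d$ for some $d\le j$. Finally, a free-by-$\ZZ^d$ group has dimension at most $d+1$, so $d=j=n-1$.
\end{proof}

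\begin{example}
For $G=\gen{a,b,c}*\gen{x}$, the character dual to $a$ gives $\cP_1=\{\gen{b,c}\}$. The character dual to $b$ is end-periodic on each conjugate of $\gen{b,c}$, with cyclic kernel, so $\cP_2$ is empty. The common kernel of the two characters is freely generated by conjugates of $c$ and $x$. Thus $G$ is free-by-$\ZZ^2$, in agreement with $\cd_\QQ G=3$.
\end{example}

\subsubsection{From finite presentations to finite classifying spaces}
This is the only place where specialness enters.

\begin{lemma}\label{lem:special}
Every finitely generated coherent subgroup $X$ of a right-angled Artin group $A_\Gamma$ has a finite classifying space.
\end{lemma}

\begin{proof}
We induct on the number of vertices of $\Gamma$, the empty graph being trivial. For a vertex $v$, the group $A_\Gamma$ is an HNN extension of $A_{\Gamma-v}$. Let $T$ be its Bass--Serre tree. A finitely presented group acting on a tree $T$ also acts cocompactly on a tree $T'$ that has finitely generated vertex and edge stabilizers and admits an equivariant map to $T$; see \cite[Theorem VI.4.4]{DD} or \cite[Proposition 2.2]{GL}. Apply this to $X$. Each stabilizer in $T'$ fixes a point of $T$, so it is a finitely generated coherent subgroup of a conjugate of $A_{\Gamma-v}$. By induction it has a finite classifying space. Assembling these over the finite graph $X\backslash T'$ gives one for $X$.
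\end{proof}

\subsection{Groups without \texorpdfstring{$\ZZ^2$}{Z2} subgroups}
We begin by identifying the groups that can occur at the last stage of the construction. The argument is a familiar one from the study of hyperbolic extensions.

\begin{lemma}\label{lem:surface}
Let $G$ be torsion-free, with no subgroup isomorphic to $\ZZ^2$. Suppose $P\le G$ is finitely generated, one-ended, virtually free-by-cyclic, and has depth $j\ge1$. Then $P$ is a closed hyperbolic surface group, and $j=1$.
\end{lemma}

\begin{proof}
A finitely generated free-by-cyclic group is hyperbolic relative to finitely many (finitely generated free)-by-cyclic subgroups \cite[Theorem 1.1]{LintonGeom}. In the absence of $\ZZ^2$, these subgroups are hyperbolic by Brinkmann's theorem \cite{Brinkmann}. Hence $P$ is hyperbolic.

Let $P\trianglelefteq Y$ with $Y/P\cong\ZZ^j$. No element of $Y-P$ commutes with a nontrivial element of $P$, since the two would generate $\ZZ^2$. Therefore $\ZZ^j$ embeds in $\Out(P)$, and none of its nontrivial elements fixes a nontrivial conjugacy class of $P$.

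A one-ended torsion-free hyperbolic group with infinite outer automorphism group splits over $\ZZ$ \cite{BF}. Unless it is a closed surface group, it then has a nontrivial canonical JSJ decomposition, with finitely many conjugacy classes of infinite cyclic edge groups \cite{Bowditch}. A finite-index subgroup of $\Out(P)$ would fix the conjugacy class of a generator of one of these, which we have ruled out. So $P$ is a closed hyperbolic surface group, and the nontrivial elements of $\ZZ^j$ are pseudo-Anosov. The centralizer of a pseudo-Anosov class is virtually cyclic, so $j=1$.
\end{proof}

\hyperbolicTheorem

\begin{proof}
Suppose $G$ is coherent. We may assume that it is RFRS and lies in a right-angled Artin group. Consider the pairs $(P,j)$, where $P\le G$ is finitely generated and one-ended, and has depth $j\ge1$. We claim that every such $P$ is a closed hyperbolic surface group.

If any pairs exist, the values of $j$ are bounded by \cref{lem:special,lem:dimension}. Let $(P,j)$ be any pair for which $j$ is largest, and use \cref{thm:end-periodic} to choose a virtual character that is end-periodic on $P$. By \cref{lem:depth} and maximality, $K\cap P$ has no core factors. It is thus free, and $P$ is virtually free-by-cyclic. \Cref{lem:surface} shows that $P$ is a closed hyperbolic surface group and that $j=1$. So every pair has the largest value of $j$, and the claim follows.

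Now choose a virtual character that is end-periodic on $G$ itself. The core factors of $K$ have depth $1$ by \cref{lem:depth}, so they are closed hyperbolic surface groups. Thus $H=K\rtimes\ZZ$ has the required form. Since $\cd K\le2$, we have $\cd H\le3$.

Conversely, suppose $G$ is virtually of this form. By the Kurosh theorem, the form is inherited by finite-index subgroups, so we may assume that $G=L\rtimes\ZZ$ is RFRS, with $L=S_1*\dots*S_m*F$. If $m=0$, then $G$ is coherent by \cref{thm:polycyclic}. Otherwise, apply \cref{thm:end-periodic} to $S_1,\dots,S_m$. The kernel $K$ meets each conjugate of each $S_i$ in a subgroup of infinite index, and such subgroups are free. So $K\cap L$ is free. It is the kernel of a homomorphism $H\to\ZZ^2$, and \cref{thm:polycyclic} again shows that $G$ is coherent.
\end{proof}

\subsection{Poincar\'e duality groups}
Our last result reads off from the same construction which aspherical manifolds can occur. Here the torus and Klein bottle count as surfaces.

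\begin{corollary}\label{cor:PD}
Let $G$ be a virtually special Poincar\'e duality group of dimension $n\ge2$. Then $G$ is coherent if and only if it is virtually (closed surface group)-by-$\ZZ^{n-2}$.
\end{corollary}

\begin{proof}
The commutator subgroup of a closed aspherical surface group is free and characteristic. So a group of the stated form is virtually free-by-polycyclic, and hence coherent.

Conversely, suppose $G$ is coherent. We may assume that it is RFRS and lies in a right-angled Artin group. Since $\cd_\QQ G=n$, the construction in the proof of \cref{thm:main} stops at $j=n-1$, so there is some $P\in\cP_{n-2}$. It is normal in a subgroup $Y$ with $Y/P\cong\ZZ^{n-2}$, and it has a finite classifying space by \cref{lem:special}. As $P$ is not free, \cref{lem:dimension} gives $\cd Y\ge n$. Subgroups of infinite index in $G$ have dimension less than $n$ \cite{Strebel}, so $Y$ has finite index and is itself a Poincar\'e duality group of dimension $n$. By \cref{lem:dimension}, $P$ is then a Poincar\'e duality group of dimension two. These are the closed aspherical surface groups, by the theorem of Eckmann, M\"uller and Linnell \cite[Chapter V]{DD}.
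\end{proof}

\begin{thebibliography}{JZL25}

\bibitem[Ago08]{Agol08} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem[Ago13]{Agol13} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[BF95]{BF} M.~Bestvina and M.~Feighn, \emph{Stable actions of groups on real trees}, Invent. Math. \textbf{121} (1995), 287--321.

\bibitem[Bow98]{Bowditch} B.~H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. \textbf{180} (1998), 145--186.

\bibitem[Bri00]{Brinkmann} P.~Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. \textbf{10} (2000), 1071--1089.

\bibitem[BS78]{BS} R.~Bieri and R.~Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. \textbf{53} (1978), 258--278.

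\bibitem[Coh06]{Cohn} P.~M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[DD89]{DD} W.~Dicks and M.~J. Dunwoody, \emph{Groups acting on graphs}, Cambridge University Press, 1989.

\bibitem[Dun79]{Dunwoody} M.~J. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. (3) \textbf{38} (1979), 193--215.

\bibitem[FH99]{FH} M.~Feighn and M.~Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. (2) \textbf{149} (1999), 1061--1077.

\bibitem[Fis24]{Fisher} S.~P. Fisher, \emph{On the cohomological dimension of kernels of maps to $\ZZ$}, preprint, 2024.

\bibitem[FLS26]{FLS} S.~P. Fisher, M.~Linton and P.~S\'anchez-Peralta, \emph{Coherent RFRS groups}, preprint, 2026.

\bibitem[GL17]{GL} V.~Guirardel and G.~Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque \textbf{395} (2017).

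\bibitem[HW10]{HW} F.~Haglund and D.~T. Wise, \emph{Coxeter groups are virtually special}, Adv. Math. \textbf{224} (2010), 1890--1903.

\bibitem[JZ24]{JZ} A.~Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup rigid}, preprint, 2024.

\bibitem[JZL25]{JZL} A.~Jaikin-Zapirain and M.~Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. (2) \textbf{201} (2025).

\bibitem[Kap13]{Kapovich} M.~Kapovich, \emph{Noncoherence of arithmetic hyperbolic lattices}, Geom. Topol. \textbf{17} (2013), 39--71.

\bibitem[Kie20]{Kielak} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. \textbf{33} (2020), 451--486.

\bibitem[KL24]{KL} D.~Kielak and M.~Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. \textbf{34} (2024); arXiv:2302.11500.

\bibitem[Lew69]{Lewin} J.~Lewin, \emph{Free modules over free algebras and free group algebras: the Schreier technique}, Trans. Amer. Math. Soc. \textbf{145} (1969), 455--465.

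\bibitem[Lin25a]{LintonEmb} M.~Linton, \emph{Embedding finitely generated free-by-cyclic groups in \{finitely generated free\}-by-cyclic groups}, arXiv:2510.10178.

\bibitem[Lin25b]{LintonGeom} M.~Linton, \emph{The geometry of subgroups of mapping tori of free groups}, arXiv:2510.03145.

\bibitem[L\"uc02]{Luck} W.~L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Pas89]{Passman} D.~S. Passman, \emph{Infinite crossed products}, Academic Press, 1989.

\bibitem[Smi25]{Smith} A.~R. Smith, \emph{Embeddings of mapping tori for end-periodic graph maps}, arXiv:2511.14976.

\bibitem[Str77]{Strebel} R.~Strebel, \emph{A remark on subgroups of infinite index in Poincar\'e duality groups}, Comment. Math. Helv. \textbf{52} (1977), 317--324.

\bibitem[Wis20]{Wise} D.~T. Wise, \emph{An invitation to coherent groups}, in: What's next? The mathematical legacy of William P. Thurston, Ann. of Math. Stud. \textbf{205}, Princeton University Press, 2020.

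\end{thebibliography}
\end{document}
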